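# KdV and the Tautological Ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the infinitesimal integrable deformations of the dispersionless KdV hierarchy at order $\epsilon^{2g}$ are dual to the Faber–Zagier ring of the moduli space $M_g$. In degrees $d<2g/5$ we show that all of these deformations come from Hodge integrals. This determines the tautological ring of $M_g$ in those degrees, and proves the conjectures of Faber and Zagier on its relations and Betti numbers there.

## 1. Introduction

This paper counts deformations of KdV and uses the count to compute part of the tautological ring of $M_g$. Gieseker [G] obtained one deformation of the KdV hierarchy from the Toda lattice, by means of algebraic curves. To ask how many deformations there are, it is natural to start from the dispersionless hierarchy, of which KdV is itself a deformation.

Let $R_0=\mathbf C[u_0,u_1,\dots]$, with the derivation $\partial u_k=u_{k+1}$. We give $u_k$ *order* $k$ and write $\int P$ for the class of $P$ modulo $\partial R_0$. These classes form a Lie algebra under
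$$\Big\{\int P,\int Q\Big\}=\int\frac{\delta P}{\delta u}\,\partial\,\frac{\delta Q}{\delta u}.$$
The elements $H_f=\int f(u_0)$, with $f$ a polynomial, commute. They generate the dispersionless KdV flows $u_t=f''(u)u_x$.

An *infinitesimal deformation of order $m$* is a family
$$K_f=\int\sum_{k\ge3}f^{(k)}(u_0)P_k \tag{1.0.1}$$
with $\{K_f,H_e\}=\{K_e,H_f\}$ for all polynomials $e,f$. Here the sum is finite and $P_k\in\mathbf C[u_1,u_2,\dots]$ has order $m$. Thus the $H_f+\epsilon^mK_f$ commute to first order, and translations and the Galilean symmetry are preserved. KdV is the case $K_f=-\frac1{24}\int f'''u_1^2$.

A deformation is *trivial* if $K_f=\{\int P,H_f\}$ for some $P\in\mathbf C[u_1,u_2,\dots]$. It has *type* $(g,d)$ if $m=2g$ and each $P_k$ is homogeneous of degree $g-d+k-3$. Let $\mathrm{Def}(g,d)$ be the space of deformations of type $(g,d)$ modulo trivial ones.

Now let $g\ge2$ and $\Lambda=\mathbf C[\kappa_1,\kappa_2,\dots]$, with $\deg\kappa_k=k$. The tautological ring $R^*(M_g)$ is the image of $\Lambda$ in the Chow ring of $M_g$. Everything below also holds for its image in cohomology. Put $\kappa_0=2g-2$, and for a power series $h(z)$ set
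$$E(h)=\exp\Big(-\sum_{k\ge0}\kappa_k\,[z^k]\log h\Big).$$
Let
$$A=\sum_i\frac{(6i)!}{(3i)!(2i)!}z^i,\qquad B=\sum_i\frac{(6i)!}{(3i)!(2i)!}\,\frac{6i+1}{6i-1}z^i,$$
$$\Psi=(1+t_3z+t_6z^2+\cdots)A+(t_1+t_4z+t_7z^2+\cdots)B.$$
The monomials $t^\mu$ are indexed by partitions $\mu$ with no part congruent to $2$ modulo $3$. Throughout we write
$$n=3d-g-1.$$
The *Faber–Zagier relations* of degree $d$ are the degree $d$ parts of
$$[t^\mu]\,E(\Psi),\qquad |\mu|\le n,\quad |\mu|\equiv n \pmod 2. \tag{1.0.2}$$
Pandharipande and Pixton [PP] proved that they vanish in $R^*(M_g)$. Let $R^d_{FZ}(M_g)$ be the quotient of $\Lambda_d$ by their span.

The number of $\mu$ in (1.0.2) is $a(n)$, the number of partitions of $n$ with no part equal to $5,8,11,\dots$. We put $a(n)=0$ for $n<0$, and write $p(d)$ for the number of all partitions of $d$.

**Theorem 1.1.** *Every infinitesimal deformation of odd order $m\ge3$ is trivial. For $g\ge2$, the space $\mathrm{Def}(g,d)$ is canonically dual to $R^d_{FZ}(M_g)$.*

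Thus every linear form on $R^d(M_g)$ gives a deformation. The known examples are the Hodge integrals
$$\alpha\mapsto\int_{\overline M_g}\alpha\,\beta\,\lambda_g\lambda_{g-1},\qquad \beta\in\Lambda_{g-2-d}. \tag{1.1.1}$$
Our main result says that there are no other deformations in a large range.

**Theorem 1.2.** *Let $g\ge2$ and $0\le d<2g/5$. Every element of $\mathrm{Def}(g,d)$ is of the form (1.1.1). Moreover:*

1. *The Faber–Zagier relations of degree $d$ are linearly independent, and they span all relations in $R^d(M_g)$.*
2. $\dim R^d(M_g)=p(d)-a(3d-g-1)$.
3. *No non-zero class in $R^d(M_g)$ has zero product with all of $R^{g-2-d}(M_g)$.*

Statement (3) is the part of Faber's perfect pairing conjecture [F1] which concerns classes of degree $d$. Statements (1) and (2) are the predictions of Faber and Zagier, made for $2d\le g-2$ (see [F1], [F2]). Homological stability shows that there are no relations up to degree about $g/3$ (see [B]). Beyond that degree the predictions have been checked by computer in low genus. To our knowledge, Theorem 1.2 is the first determination of $R^d(M_g)$ for a positive proportion of the degrees above $g/3$.

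Here is the idea of the proofs. Every deformation becomes trivial once we allow division by $u_1$. The trivializing element has a residue at a critical point of $u(x)$, and this residue is a linear form on $\Lambda$. The only constraint on it arises when two critical points collide, and the constraint turns out to be (1.0.2).

The difficulty in Theorem 1.2 is to show that there are enough Hodge integrals. These are also residues, of expressions in the iterated integrals of the width of the graph of $u(x)$. Lemma 4.2.1 contains the essential step. It gives coordinates $W_0,W_1,\dots$ in which the iterated integrals are governed by a system of quadratic one-forms, and in which the Hodge integrals include the residues of all forms with poles only along $W_0=0$. The missing linear forms are then supported on $W_0=W_1=0$, where we can count them. The parts congruent to $2$ modulo $3$ drop out because a certain hypergeometric function is not algebraic.

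Trivialization by division by $u_1$ is the quasi-triviality of Dubrovin [D] and Liu and Zhang [LZ]. That the Faber–Zagier relations are polar parts at an $A_2$ singularity is due to Pandharipande, Pixton and Zvonkine [PPZ] and to Janda [J]. Deformations of KdV were related to Hodge integrals in [DLYZ] and [BR]. The universality conjecture of [DLYZ], for deformations with a non-zero $\epsilon^2$ term, is proved in [H]. The slope $2/5$ agrees with the secondary stability range of Galatius, Kupers and Randal-Williams [GKR], which we do not use.

## 2. Residues of Differential Polynomials

### 2.1

Let $R_1=R_0[1/u_1]$. The derivation $\partial$ raises the order of a pole along $u_1=0$. So if $T\in R_1$ and $\partial T\in R_0$, then $T\in R_0$. In particular $R_0/\partial R_0$ embeds in $R_1/\partial R_1$.

For $P\in R_1$ of order $m$, put
$$T(P)=P-\sum_{k\ge1}\sum_{i=0}^{k-1}u_{k-i}(-\partial)^i\frac{\partial P}{\partial u_k}.$$
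Telescoping and integration by parts give
$$\partial T(P)=u_1\frac{\delta P}{\delta u},\qquad \int T(P)=(1-m)\int P. \tag{2.1.1}$$

Let $U(x)=u_0+u_2x^2/2!+u_3x^3/3!+\cdots$ be the general germ with a non-degenerate critical point. For $P\in R_0[1/u_1u_2]$ define
$$\operatorname{res}P=\operatorname{Res}_{x=0}P(U,U',U'',\dots)\,dx\ \in\ \mathbf C[u_0,u_2^{\pm1},u_3,\dots].$$

**Lemma 2.1.2.** *The map $\operatorname{res}$ is onto, with kernel $R_0[1/u_2]+\operatorname{Im}\partial$. The same holds if $u_0$ is omitted throughout. If $P\in R_1$ and $\operatorname{res}P=0$, then $T(P)\in R_0$.*

*Proof.* The stated subspace clearly has residue zero. Subtracting derivatives $\partial(Zu_2^{-1}u_1^{1-k})$ with $Z$ free of $u_1$, we can reduce any $P$ modulo this subspace to the form $Zu_2/u_1$. The residue of this element is $Z$.

Now suppose $P\in R_1$ has residue zero. Then $\delta P/\delta u$ lies in both $R_0[1/u_1]$ and $R_0[1/u_2]$, hence in $R_0$. Apply (2.1.1). ∎

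### 2.2

For a series $h=\sum h_kz^k$, put
$$w_h(u)=\sum_k h_k\,\frac{u^{k+1/2}}{(3/2)_k},$$
where $(a)_k=a(a+1)\cdots(a+k-1)$. Let $I$ denote integration from $0$ to $u$. Then $w_{zh}=Iw_h$.

Write $U-u_0=u_2\xi^2/2$ and $x=\xi+b_2\xi^2+b_3\xi^3+\cdots$. Then
$$\mathbf C[u_2^{\pm1},u_3,\dots]=\mathbf C[u_2^{\pm1},b_2,b_3,\dots].$$
The difference of the two solutions of $U(x)=u_0+u$ is the *width* of the germ. It equals $(8/u_2)^{1/2}w_h(u)$, where $h_0=1$ and $h_k=(3/2)_k(2/u_2)^kb_{2k+1}$. Note that $h_k$ has order $0$ and degree $-k$ in the $u_j$.

The flow of $H_f$ replaces $x$ by $x-tf''(U)$. Apart from a translation, this changes only the even $b_k$. So for $Y=\int P$ with $P\in\mathbf C[u_1^{\pm1},u_2,\dots]$,
$$\operatorname{res}\{Y,H_f\}=-\sum_{k\ge1}f^{(k+2)}(u_0)\frac{(u_2/2)^k}{k!}\,\frac{\partial\operatorname{res}Y}{\partial b_{2k}}. \tag{2.2.1}$$

We give $h_k$ degree $k$. A linear form $\varphi$ on $\Lambda_d$ determines the polynomial $F(h)=\varphi(E(h)_d)$ in $h_1,h_2,\dots$, where $h_0=1$. This identifies $\Lambda_d^\vee$ with the polynomials of degree $d$.

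**Proposition 2.2.2.** *Deformations of odd order $m\ge3$ are trivial. For $g\ge2$, $\mathrm{Def}(g,d)$ is isomorphic to the space of $F\in\Lambda_d^\vee$ such that $u_2^{g-1}F(h)$ is the residue of an element of $\mathbf C[u_1^{\pm1},u_2,\dots]$.*

*Proof.* Let $K$ be a deformation of order $m\ge3$. We first show that $K_f=\{Y,H_f\}$ for a unique $Y=\int P$ of order $m-1$, with $P\in\mathbf C[u_1^{\pm1},u_2,\dots]$.

Take $u=u_0$ as the independent variable, and put $x_k=d^kx/du^k$ and $\phi=f''$. Then
$$K_f=\int\sum_{k\ge1}\phi^{(k)}Q_k\,du=\int\phi N\,du,$$
where $Q_k$ and $N$ are homogeneous of degree $1-m$ in the $x_k$. Bracketing with $H_f$ is differentiation in the direction $\delta x=-\phi$.

Suppose $L$ is homogeneous of non-zero degree and $\int\phi L\,du=0$ for all polynomials $\phi$. Then $L=0$, because the adjoint of its linearization kills every $\phi$. So the commutation relation for $K$ says that the linearization of $N$ is self-adjoint. By Euler's identity, $(2-m)N$ is the variational derivative of $\int\sum x_kQ_k\,du$. This gives $Y$. If $\{Y,H_f\}=0$ for all $f$, the same remark shows that $Y$ has variational derivative zero, so $Y=0$ by (2.1.1).

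Conversely, for any such $Y$, the family $\{Y,H_f\}$ satisfies the commutation relation. It has the form (1.0.1), except that the $P_k$ may have poles. The operation $T$ preserves this form. By Lemma 2.1.2 and (2.1.1), the poles can be removed exactly when (2.2.1) vanishes for all $f$. This means that $\operatorname{res}Y\in\mathbf C[u_2^{\pm1},h_1,h_2,\dots]$. For the same reasons, the deformation is trivial exactly when $\operatorname{res}Y=0$.

Finally, $\operatorname{res}Y$ has order $m-2$, so it vanishes if $m$ is odd. In type $(g,d)$ it has degree $g-1-d$ in the $u_j$, so it equals $u_2^{g-1}F(h)$ with $F$ of degree $d$. ∎

### 2.3

The next lemma will be used twice. If $\mathcal O$ is $C[r,v]$ or $C[[r,v]]$ for a $\mathbf C$-algebra $C$, put
$$\mathsf H=\mathcal O[1/rv]\big/\big(\mathcal O[1/r]+\mathcal O[1/v]\big)=\bigoplus_{i,j\ge1}C\,r^{-j}v^{-i}.$$

**Lemma 2.3.1.** *Let $D$ be a continuous derivation of $\mathcal O=C[[r,v]]$ with $Dv=1$. Then $\mathcal B=\ker D$ maps isomorphically onto $\mathcal O/v\mathcal O$, and $\mathcal O=\mathcal B[[v]]$. Let $s\in\mathcal B$ correspond to $r$. Taking the coefficient of $v^{-1}$ gives an isomorphism*
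$$\mathsf H/D\mathsf H\ \cong\ \mathcal B[1/s]/\mathcal B.$$

*Proof.* The map $b\mapsto\sum_i(-v)^iD^ib/i!$ is a ring homomorphism onto $\mathcal B$ with kernel $v\mathcal O$. Taylor's formula then gives $\mathcal O=\mathcal B[[v]]$, with $D=\partial/\partial v$.

Since $v$ divides $r-s$, inverting $r$ and inverting $s$ have the same effect on $\mathcal O[1/v]/\mathcal O$. So $\mathsf H=\bigoplus_{i\ge1}v^{-i}\,\mathcal B[1/s]/\mathcal B$, and the result follows. ∎

## 3. Colliding Critical Points

### 3.1

Let $\nu_0=A$ and $\nu_j=\partial\Psi/\partial t_j$. Define $\phi$ by $432u=\sin^2(3\phi/2)$.

**Lemma 3.1.1.** *$w_{\nu_j}$ is a linear combination of the $\sin k\phi$ with $k\le j+1$, $k\equiv j+1 \pmod 2$ and $3\nmid k$. The term $\sin(j+1)\phi$ occurs.*

*Proof.* The coefficients of $A$ and $B$ are $432^i(\frac16)_i(\frac56)_i/i!$ and $-432^i(-\frac16)_i(\frac76)_i/i!$. The identity
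$${}_2F_1\Big(\frac{1+a}2,\frac{1-a}2;\frac32;\sin^2\theta\Big)=\frac{\sin a\theta}{a\sin\theta}$$
shows that $w_A$ and $w_B$ are non-zero multiples of $\sin\phi$ and $\sin2\phi$. For $3\nmid k$, the function $I\sin k\phi$ is a non-zero multiple of
$$\frac{\sin(k-3)\phi}{k-3}-\frac{\sin(k+3)\phi}{k+3}.$$
Since $\nu_{j+3}=z\nu_j$, the lemma follows by induction. ∎

We extend $F\in\Lambda_d^\vee$ to series with $h_0\neq0$ by setting $F(h)=h_0^{2-2g}F(h/h_0)$. Then $[t^\mu]F(\Psi)$ is the value of $F$ on the relation (1.0.2).

### 3.2

*Proof of Theorem 1.1.* By Proposition 2.2.2, we must decide when $Z=u_2^{g-1}F(h)$ is the residue of an element of $\mathbf C[u_1^{\pm1},u_2,\dots]$.

Form $\mathsf H$ with $r=u_1$, $v=u_2$ and $C=\mathbf C[u_3,u_4,\dots]$. By Lemma 2.1.2, the obstruction is the class of $P=Zu_2/u_1$ in $\mathsf H/\partial\mathsf H$.

The map $\partial$ is injective on $\mathsf H[1/u_3]/\mathsf H$. Indeed, if $u_k$ is the highest variable occurring in a non-zero element $\eta$, then $k\ge3$, and the coefficient of $u_{k+1}$ in $\partial\eta$ is $\partial\eta/\partial u_k\ne0$. So we may invert $u_3$ without losing the obstruction.

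Apply Lemma 2.3.1 to $D=u_3^{-1}\partial$, and consider the germ
$$U=sx+u_3x^3/3!+u_4x^4/4!+\cdots.$$
The obstruction becomes the polar part in $s$ of the residue of $P\,dx$ at the inflection point $x=0$. The other poles of $P\,dx$ are the two critical points near $0$, where the residues are the values $Z_+$ and $Z_-$ of $Z$. The sum of all three residues is regular in $s$, by Weierstrass division. Thus the obstruction vanishes exactly when $Z_++Z_-$ has no pole at $s=0$.

By the versality of the $A_2$ singularity, we can test this on the family
$$U=\text{const}+\xi^3-3\sigma^2\xi,\qquad x=\sum_k e_k\xi^k.$$
Here the $e_k$ are indeterminates, $e_1$ is invertible, and $\sigma^2$ is a unit times $s$.

Put $\xi=2\sigma\cos\theta$. The $\sigma^k\cos k\theta$ form a basis of the polynomials in $\xi$ over $\mathbf C[\sigma^2]$. Near the critical point $\theta=2\pi/3$, the two points $\theta=2\pi/3\pm\phi$ have the same value of $U$. This value differs from the critical value by $-4\sigma^3\sin^2(3\phi/2)$. So the width is
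$$\sum_{3\nmid k}e_k'\,\sigma^k\sin k\phi,$$
where $e'_k$ is a power series in $\sigma^2$ whose constant term is a non-zero multiple of $e_k$.

By Lemma 3.1.1, the width equals $\sigma e\,w_\Psi$, with $\Psi$ evaluated at the arguments $\sigma^jt_j$. Here $e$ is a unit, and $\sigma^2$, $e$ and the $t_j$ are independent parameters. Homogeneity now gives
$$Z_+=\text{const}\cdot e^{2-2g}\,\sigma^{g-1-3d}\sum_\mu\sigma^{|\mu|}\,t^\mu\,[t^\mu]F(\Psi).$$
The value $Z_-$ is obtained by replacing $\sigma$ by $-\sigma$.

The exponent of $\sigma$ in the term $t^\mu$ is $|\mu|-n-2$. It is negative and even exactly for the $\mu$ in (1.0.2). So the obstruction vanishes exactly when $F$ kills the Faber–Zagier relations. ∎

### 3.3

We give $t_j$ weight $j$.

**Proposition 3.3.1.** *If $d\ge2n$, the relations (1.0.2) of degree $d$ are linearly independent.*

*Proof.* We show that $F\mapsto F(\Psi)$ maps $\Lambda_d^\vee$ onto the polynomials in the $t_j$ modulo terms of weight greater than $n$.

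Let $\eta_k=h_kh_0^{k-1}/h_1^k$ for $k\ge2$, and give $\eta_k$ degree $k$. The functions $F(h)$ are exactly the products of $h_0^{2-2g-d}h_1^d$ with polynomials in the $\eta_k$ of degree at most $d$. The first factor is a unit at $h=\Psi$, so we may ignore it.

We claim that for $j\ge1$, the series $A$, $zA'$ and $\nu_i$ $(1\le i\le j)$ are independent modulo $z^{2j+1}$. Multiply them by $z$ and use the identity
$$A+B=144z(A+6zA').$$
We obtain the span of $zA$, $A+B$ and the $z\nu_i$. By Lemma 3.1.1, these correspond to sine polynomials of the distinct degrees $4$, $2$ and $i+4$, which involve at most $j+3$ frequencies in all. By Vandermonde, a non-zero combination vanishes at $\phi=0$ to order at most $2j+5$. Divisibility by $z^{2j+2}$ would give order at least $4j+5$. This proves the claim.

At $h=A$, the differentials $d\eta_2,\dots,d\eta_{2j}$ span the linear forms in $h_0,\dots,h_{2j}$ which kill $A$ and $zA'$. So for each variable $t_j$ there is a polynomial $q_j$ in the $\eta_k$, of degree at most $2j$, with the following property: $q_j(\Psi)$ has no constant term, and its linear part is $t_j$ plus later variables.

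By induction on $j$, we can also arrange that $q_j(\Psi)$ has no terms of weight less than $j$. Such terms are non-linear, and we remove them by subtracting products of two or more earlier $q_i$ of total weight less than $j$. This changes neither the linear part nor the bound on the degree.

Now $\prod_aq_{\mu_a}$ has degree at most $2|\mu|$. Its value at $\Psi$ is $t^\mu$, plus longer monomials of the same weight, plus terms of higher weight. These products, for $|\mu|\le n$, give the surjectivity. ∎

## 4. Hodge Integrals and Integral Curves

### 4.1

We use the following known facts. The space $R^{g-2}(M_g)$ is one dimensional, and integration against $\lambda_g\lambda_{g-1}$ is an isomorphism from it to $\mathbf C$ ([L], [F1]). If $k_1+\dots+k_\ell=g-2$, then
$$\sum_{\tau\in S_\ell}\kappa_\tau=\frac{(2g-3+\ell)!\,(2g-1)!!}{(2g-1)!\,\prod_i(2k_i+1)!!}\,\kappa_{g-2}. \tag{4.1.1}$$
Here $\kappa_\tau$ has one factor for each cycle of $\tau$, whose index is the sum of the $k_i$ in that cycle. This is Faber's intersection number formula, proved in [GP], [LX] and [BS].

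Fix $d\le g-2$ and put $c=g-2-d$. Let $G\subset\Lambda_d^\vee$ be the space of the forms (1.1.1).

**Lemma 4.1.2.** *$G$ is spanned by the polynomials*
$$\operatorname{Res}_{u=0}\ w_h^{2-2g-\ell}\prod_{i=1}^\ell I^{m_i}w_h\ du,\qquad m_i\ge1,\quad\sum m_i=c.$$

*Proof.* For $h_0=1$, the exponential formula gives
$$E(h)=\sum_\ell\frac{(-1)^\ell}{\ell!}\sum_{k_i\ge1}h_{k_1}\cdots h_{k_\ell}\sum_{\tau\in S_\ell}\kappa_\tau.$$
By (4.1.1) and the binomial theorem, the degree $g-2$ part of $E(h)$ is a fixed non-zero class times $\operatorname{Res}w_h^{2-2g}du$.

Replace $h$ by $hh'$. We have $E(hh')=E(h)E(h')$ and $w_{hh'}=\sum h'_mI^mw_h$. The coefficients of $E(h')$ span $\Lambda$. So $G$ is spanned by the coefficients of the monomials of degree $c$ in $h'$. Up to non-zero constants, these are the stated residues. ∎

### 4.2

Let $\mathcal P=\mathbf C[W_0,W_1,\dots]$, and let $\Omega$ be its module of one-forms. We write $r=W_0$ and $v=W_1$, and give $W_k$ and $dW_k$ bidegree $(1,k)$. Put
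$$W=\sum_kW_k\zeta^k,\qquad\chi=\sum_k\frac{dW_k}{1-4k}\,\zeta^k,$$
so that $dW=\chi-4\zeta\chi'$, where the prime denotes $\partial/\partial\zeta$. Define one-forms $\vartheta_k$ by $\chi W'-2\chi'W=\sum\vartheta_k\zeta^k$. Explicitly,
$$\vartheta_k=\sum_{i+j=k+1}\frac{j-2i}{1-4i}\,W_j\,dW_i,\qquad\vartheta_0=v\,dr+\tfrac23\,r\,dv.$$
An *integral curve* is a formal curve on which $\vartheta_k=0$ for all $k\ge1$.

Set
$$J_m=\frac1{(3/2)_{2m}}\ \partial_\zeta^m\,W^{2m+1/2}\Big|_{\zeta=0}.$$
Then $J_0=r^{1/2}$, and $J_m$ has bidegree $(2m+\frac12,m)$. For $m\ge1$, the quotient $J_m/J_0$ is a non-zero multiple of $r^{2m-1}W_m$ plus a polynomial in $r,W_1,\dots,W_{m-1}$. Hence
$$\mathcal P[r^{-1/2}]=\mathbf C[J_0^{\pm1},J_1,J_2,\dots].$$

**Lemma 4.2.1.** *On an integral curve, $dJ_m=J_{m-1}\vartheta_0$ for all $m\ge1$.*

*Proof.* Let $X=W^{2m-1/2}/(3/2)_{2m-1}$ and $X_1=W^{2m-3/2}/(3/2)_{2m-2}$. Then $X'=W'X_1$ and $(2m-\frac12)X=WX_1$. Evaluating at $\zeta=0$, we find
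$$\begin{aligned}dJ_m&=\partial_\zeta^m\big[(\chi-4\zeta\chi')X\big]\\&=\partial_\zeta^{m-1}\big[(1-4m)\chi'X+\chi W'X_1\big]\\&=\partial_\zeta^{m-1}\big[(\chi W'-2\chi'W)X_1\big].\end{aligned}$$
On an integral curve, $\chi W'-2\chi'W$ equals $\vartheta_0$, which is independent of $\zeta$. The last line is then $J_{m-1}\vartheta_0$. ∎

### 4.3

Modulo $r$, the form $\varthe_k$ is $\frac{1-2k}{1-4k}v\,dW_k$ plus terms in the earlier $dW_i$. So $dr,\vartheta_1,\vartheta_2,\dots$ is a basis of $\Omega[1/v]$ modulo any power of $r$. It follows that there is a unique integral curve
$$W_k(r)\in\mathbf C[y_1^{\pm1},y_2,\dots][[r]],\qquad W_k(0)=y_k\quad(k\ge1),$$
where the $y_k$ are indeterminates of bidegree $(1,k)$.

On this curve put $u=\int_0^r\vartheta_0=y_1r+\cdots$, and define $h$ by
$$r^{1/2}=y_1^{-1/2}\,w_h(u).$$
Then $h_0=1$, and $h_k$ has bidegree $(-2k,-k)$. Each $J_m$ vanishes at $r=0$, so Lemma 4.2.1 gives
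$$J_m=y_1^{-1/2}\,I^mw_h. \tag{4.3.1}$$

The $W_k(r)$ are polynomials in $J_0^{\pm1},J_1,J_2,\dots$. By (4.3.1), their constant terms $y_k$ lie in $\mathbf C[y_1^{\pm1},h_1,h_2,\dots]$. So this ring equals $\mathbf C[y_1^{\pm1},y_2,y_3,\dots]$.

Grade it by the second degree minus the first. Then $y_1$ has degree $0$, while $h_k$ and $y_{k+1}$ both have degree $k$. Counting ranks shows that the $h_k$ are algebraically independent over $\mathbf C[y_1^{\pm1}]$. Thus $F\mapsto y_1^{g-1}F(h)$ identifies $\Lambda_d^\vee$ with the part of $\mathbf C[y_1^{\pm1},y_2,\dots]$ of bidegree
$$\beta=(g-1-2d,\ g-1-d).$$

For $\omega\in\Omega[1/rv]$ of bidegree $\beta$, let $\operatorname{Res}\omega\in\Lambda_d^\vee$ be its residue at $r=0$ along the integral curve. This map is onto, because
$$\operatorname{Res}\big(Q(W_1,W_2,\dots)\,dr/r\big)=Q(y_1,y_2,\dots). \tag{4.3.2}$$

**Proposition 4.3.3.** *If $\omega\in\Omega[1/r]$ has bidegree $\beta$, then $\operatorname{Res}\omega\in G$.*

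*Proof.* Write $\omega$ as a linear combination of forms $M\,dJ_m$, where $m\ge0$ and $M$ is a monomial in $J_0^{\pm1},J_1,J_2,\dots$. The bidegree forces each such form to have total degree $2-2g$ in the $J$'s, and sum of indices $c+1$.

If $m\ge1$, then $M\,dJ_m=MJ_{m-1}\,du$ on the curve. Its residue lies in $G$, by (4.3.1) and Lemma 4.1.2.

If $m=0$, the exponent of $J_0$ in $M$ is at most $1-2g$, so it is not $-1$. Integration by parts reduces this case to the previous one. ∎

## 5. Counting the Relations

### 5.1

Form $\mathsf H$ from $\mathcal P$ as in 2.3. Let $\mathcal H$ be the part of bidegree $\beta$ in
$$(\mathsf H\otimes_{\mathcal P}\Omega)\Big/\Big(d\mathsf H+\sum_{k\ge1}\mathsf H\,\vartheta_k\Big).$$
The map $\operatorname{Res}$ kills exact forms, multiples of the $\vartheta_k$ with $k\ge1$, and forms with no pole along $r=0$. By Proposition 4.3.3, it induces a surjection
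$$\mathcal H\to\Lambda_d^\vee/G. \tag{5.1.1}$$

**Lemma 5.1.2.** *If $5d<2g$, then $\mathcal H$ does not change when $W_2$ is inverted.*

*Proof.* Give $W_k$ and $dW_k$ height $3-k$. Forms of bidegree $\beta$ have height $2g-2-5d\ge-1$. The $dW_k$ have height at most $3$, and the $\vartheta_k$ with $k\ge1$ have height at most $4$. So if $f\,dW_k$, $f\vartheta_k$ or $df$ has bidegree $\beta$, then $f$ has height at least $-5$.

A monomial in $\mathsf H[1/W_2]$ has the form $r^{-j}v^{-i}W_2^eW_{k_1}\cdots W_{k_\ell}$, with $i,j\ge1$ and $k_a\ge3$. Its height is at most $e-5$. Hence $e\ge0$ for every monomial of $f$. So inverting $W_2$ adds neither generators nor relations in bidegree $\beta$. ∎

### 5.2

Assume from now on that $5d<2g$, and work over
$$\mathcal O=\mathbf C[W_2^{\pm1},W_3,\dots][[r,v]].$$
Give $W_k$ *weight* $k-2$. Forms of bidegree $\beta$ have weight $n+2$.

Modulo $(r,v)$, the form $\vartheta_k$ is $\frac{4-2k}{5-4k}W_2\,dW_{k-1}$ plus terms in the earlier $dW_i$. The coefficient vanishes only for $k=2$. So $dv$ and the $\vartheta_k$ with $k\ge1$, $k\neq2$ form a basis of the one-forms modulo any power of $(r,v)$.

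Let $D$ be the derivation of $\mathcal O$ with $Dv=1$ on which these $\vartheta_k$ vanish, and put $\Theta=\vartheta_2(D)$. Both are bihomogeneous, and $\Theta$ has weight $0$. Contraction with $D$ identifies $\mathcal H$ with a bihomogeneous part of $\mathsf H/(D\mathsf H+\Theta\mathsf H)$.

Apply Lemma 2.3.1, and write $\Theta=\sum\Theta_iv^i$ with $\Theta_i\in\mathcal B$ of weight $i$. For $b\in\mathcal B[1/s]$, the coefficient of $v^{-1}$ in $\Theta\,b\,v^{-i-1}$ is $\Theta_ib$. So $\mathcal H$ is a bihomogeneous part of
$$(\mathcal B[1/s]/\mathcal B)\big/(\Theta_0,\Theta_1,\dots).$$

Let $\bar\Theta_i\in\mathbf C[W_3,W_4,\dots]$ be the result of setting $s=0$ and $W_2=1$ in $\Theta_i$, where we identify $\mathcal B$ with $\mathcal O/v\mathcal O$. Put
$$\bar{\mathcal B}=\mathbf C[W_3,W_4,\dots]/(\bar\Theta_0,\bar\Theta_1,\dots),$$
graded by weight. The power of $W_2$ in a monomial is determined by the bidegree, and $s$ has weight $-2$. Filtering by the order of the pole in $s$, we obtain
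$$\dim\mathcal H\le\sum_{j\ge1}\dim\bar{\mathcal B}_{\,n+2-2j}. \tag{5.2.1}$$

### 5.3

**Lemma 5.3.1.** *If $j\equiv2\pmod 3$ and $j>0$, then $W_{j+2}$ occurs in $\bar\Theta_j$ with non-zero coefficient.*

*Proof.* Suppose not. Let $\varepsilon^2=0$, with $\varepsilon$ of weight $j$. Map $\mathcal B$ to $\mathbf C[\varepsilon]$ by
$$s\mapsto0,\qquad W_2\mapsto1,\qquad W_{j+2}\mapsto\varepsilon,$$
sending the other $W_k$ to $0$. This extends to a map $\mathcal O=\mathcal B[[v]]\to\mathbf C[\varepsilon][[v]]$ which preserves weights and carries $D$ to $d/dv$. We obtain a curve
$$W=W^0+\varepsilon\gamma(\zeta),\qquad\gamma=\sum_{k=0}^{j+2}\gamma_k\,v^{j+2-k}\zeta^k,\qquad\gamma_{j+2}=1,$$
on which $\vartheta_k=0$ for $k\ge1$, $k\ne2$.

By weight, $W^0$ has the form $\text{const}\cdot v^2+v\zeta+\zeta^2$. The equation $\vartheta_1=0$ gives
$$W^0=-\tfrac1{12}v^2+v\zeta+\zeta^2.$$
The form $\vartheta_2$ vanishes on $W^0$, so $\bar\Theta_0=0$. The only linear term which $\bar\Theta_i$ can have is $W_{i+2}$. So our assumption implies that every $\Theta_i$ maps to $0$. Thus $W$ is an integral curve.

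On it, $\vartheta_0=du$ with $u=-\frac2{27}v^3+\text{const}\cdot\varepsilon v^{j+3}$. A substitution $v\mapsto v+\text{const}\cdot\varepsilon v^{j+1}$ removes the second term and changes only $\gamma_0$ and $\gamma_1$.

Invert $v$, choose a square root of $r$, and write $J_m=J_m^0+\varepsilon Q_m$. Then $Q_m$ is a constant times $v^{3m+j+1}$. Lemma 4.2.1 gives $dQ_m=Q_{m-1}\,du$. Hence
$$Q_m=Q_0\,\frac{u^m}{(l)_m},\qquad l=\frac{j+4}3.$$
Since the $J_m$ determine $W$ and $\gamma\ne0$, we have $Q_0\neq0$.

On the other hand, the definition of $J_m$ gives
$$Q_m=\frac{m!}{2\,(1/2)_{2m}}\ [\zeta^m]\ \gamma\,(W^0)^{2m-1/2}.$$
Set $v=1$ and compare the two formulas:
$$\sum_m\tau^m\,[\zeta^m]\,\gamma\,(W^0)^{2m-1/2}=2Q_0\ {}_2F_1\big(\tfrac14,\tfrac34;\,l;\,4u\tau\big).$$
By Lagrange inversion, the left side is
$$\frac{\gamma\,(W^0)^{-1/2}}{1-2\tau W^0(W^0)'}$$
evaluated at the solution of $\zeta=\tau W^0(\zeta)^2$. So it is an algebraic function of $\tau$.

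But $l$ is a positive integer, so the right side has a logarithmic singularity at $4u\tau=1$. This is a contradiction. ∎

### 5.4

*Proof of Theorem 1.2.* By Lemma 5.3.1, $\bar{\mathcal B}$ is generated by the $W_{j+2}$ with $j\ge1$ and $j\not\equiv2\pmod 3$. These have weight $j$. So the right side of (5.2.1) is at most the number of partitions $\mu$ in (1.0.2), which is $a(n)$. By (5.1.1),
$$\dim G\ge p(d)-a(n).$$

The inequality $5d<2g$ is the same as $d\ge2n+3$. So Proposition 3.3.1 applies, and
$$\dim R^d_{FZ}(M_g)=p(d)-a(n).$$
The Faber–Zagier relations hold, so we have inclusions
$$G\ \subset\ R^d(M_g)^\vee\ \subset\ R^d_{FZ}(M_g)^\vee=\mathrm{Def}(g,d).$$
By the two dimension statements, both inclusions are equalities. The first equality is (3). The second, together with Proposition 3.3.1, gives (1) and (2). ∎

## 6. The Middle Degree?

### 6.1

Faber and Zagier expect Theorem 1.2 to hold for all $d\le(g-2)/2$. We have not proved this for $d\ge 2g/5$. The hypothesis $5d<2g$ is needed for Proposition 3.3.1 and Lemma 5.1.2. The rest of the argument has no such restriction, and it gives the following bound up to the middle degree.

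**Proposition 6.1.1.** *For $2d\le g-2$, the dimension of $R^d(M_g)$ is at least the number of partitions of $d$ into at most $g-1-2d$ parts. In particular, for fixed $\delta>0$ and $d\le(\frac12-\delta)g$,*
$$\dim R^d(M_g)=(1-o(1))\,p(d)\qquad\text{as }d\to\infty.$$

*Proof.* By (4.3.2) and Proposition 4.3.3, $G$ contains every monomial of bidegree $\beta$ in $y_1,y_2,\dots$. These monomials correspond to the stated partitions. By [EL], almost all partitions of $d$ have $O(\sqrt d\log d)$ parts. ∎

To extend Theorem 1.2 to the middle degree, one would have to understand the forms $\vartheta_k$ along $W_0=W_1=W_2=0$, and to prove the independence of the relations (1.0.2) in the larger range.
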